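\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{property}[theorem]{Property}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\C{\mathcal C}
\def\cP{\mathcal P}
\def\e{\varepsilon}
\def\TV{\mathrm{TV}}
\DeclareMathOperator{\osc}{osc}

\title{The total variation limit profile of TASEP on the circle\\ with arbitrary initial condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the total variation distance to equilibrium of TASEP on a circle of $N$ sites, at positive density and at times of order $N^{3/2}$, converges to a universal profile. The profile is the distance between the periodic KPZ fixed point and the Brownian bridge. The main step is that, for arbitrary initial conditions, weak convergence of the height function implies convergence in total variation.
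\end{abstract}

\section{Introduction}

In 1992, Gwa and Spohn \cite{GS} predicted that the totally asymmetric simple exclusion process (TASEP) on a circle of $N$ sites relaxes on the time scale $N^{3/2}$. In this process $k$ particles occupy distinct sites of $\Z/N\Z$. Each jumps one step to the right at rate one, provided that the target site is empty. The uniform measure $\pi_N$ is stationary. Put
\[\rho=k/N,\qquad \sigma=\sqrt{k(N-k)/N},\qquad \tau=N^2/\sigma,\]
and let $\eta_t$ be the configuration at time $t\tau$. The distance to equilibrium is
\[d_N(t)=\max_{\eta_0}\|\P(\eta_t\in\cdot)-\pi_N\|_\TV\,.\]
Schmid and Sly \cite{SS} proved that the mixing time is of order $\tau$ and that there is no cutoff. This leaves the problem of the \emph{limit profile}: does $d_N(t)$ converge, and to what?

The height function suggests an answer. Extend a configuration $\eta$ periodically to $\Z$, and let $h$ satisfy $h(x)-h(x-1)=\eta(x)$. Let $\C$ be the space of continuous functions on $\R/\Z$ modulo constants, with norm $\max f-\min f$. The \textbf{shape} $X(\eta)\in\C$ is the linear interpolation of
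\[x/N\mapsto (h(x)-\rho x)/\sigma\,.\]
Under $\pi_N$ the shape converges in law to the standard Brownian bridge, whose law we call $\nu$. Suppose that $\rho$ stays away from $0$ and $1$ and that $X(\eta_0)\to f$. Then the shape at time $t$, viewed in the frame moving at the characteristic speed, has a limit law $Q_t(f,\cdot)$; see Proposition \ref{p:Q}. This is the periodic KPZ fixed point of \cite{BL,BLL,ACS}, taken modulo constants.

Weak convergence only bounds the total variation distance from below. It does not exclude that the process remembers its initial condition through statistics that vanish in the scaling limit, such as local patterns or the parity of the number of particles in an arc. We prove that no such memory exists.

\begin{definition}\label{d:tv}
Laws $\mu_N$ on $k$-particle configurations \textbf{converge in total variation} to a law $\mu$ on $\C$ if $\mu\ll\nu$ and, for every bounded continuous $\varphi:\C\to\R$,
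\[\sum_\eta\big|\mu_N(\eta)-\varphi(X(\eta))\pi_N(\eta)\big|\to\int\Big|\frac{d\mu}{d\nu}-\varphi\Big|\,d\nu\,.\]
\end{definition}

The choice $\varphi=1$ gives $\|\mu_N-\pi_N\|_\TV\to\|\mu-\nu\|_\TV$. Our main result identifies the limit profile.

\begin{theorem}\label{t:profile}
Let $N\to\infty$ with $k/N$ in a compact subset of $(0,1)$. For every $t>0$,
\[d_N(t)\to \mathsf d(t):=\sup_{f\in\C}\|Q_t(f,\cdot)-\nu\|_\TV\,.\]
The function $\mathsf d$ is continuous and does not depend on the density. It satisfies $\mathsf d(0+)=1$, $\mathsf d(\infty)=0$, and $\mathsf d(t)<1$ for all $t>0$. Moreover, if $X(\eta_0)\to f$, then $\|\P(\eta_t\in\cdot)-\pi_N\|_\TV\to\|Q_t(f,\cdot)-\nu\|_\TV$.
\end{theorem}

It rests on the next theorem, which assumes nothing about the initial conditions and allows vanishing density.

\begin{theorem}\label{t:strong}
Let $\min(k,N-k)\to\infty$ and $t_N\to t\in(0,\infty)$. For any sequence of initial conditions, the shapes $X(\eta_{t_N})$ are tight in $\C$. If they converge in law to $\mu$, then the laws of $\eta_{t_N}$ converge in total variation to $\mu$.
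\end{theorem}

\begin{remark}
By Theorem \ref{t:profile}, the $\e$-mixing time divided by $\tau$ converges for all $\e\in(0,1)$ outside a countable set. By Theorem \ref{t:strong}, $Q_t(f,\cdot)\ll\nu$ for every $f\in\C$ and $t>0$. We do not obtain a closed formula for $\mathsf d$, and the proof does not cover partially asymmetric jumps.
\end{remark}

\subsection{A partial review of earlier work}
Limit profiles are known for several exclusion processes with cutoff. Lacoin \cite{La} found the profile of the symmetric process on the circle. Bufetov and Nejjar \cite{BN} treated the asymmetric process on a segment, and He and Schmid \cite{HS} the segment with one open boundary. For TASEP on the circle, Fill \cite{Fi} bounded the mixing time by $O(N^3)$. The closest result to ours is that of Schmid and Sly \cite{SS}, which determines the mixing time up to constant factors. To our knowledge, $d_N(t)$ was not known to converge for any $t>0$.

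The scaling limit of the height function is well understood. Baik and Liu \cite{BL} computed its multi-time distributions for the step initial condition. Baik, Liao and Liu \cite{BLL} treated general initial conditions, and Aggarwal, Corwin and Schmid \cite{ACS} constructed the periodic directed landscape. These results concern weak convergence.

On the line, Corwin and Hammond \cite{CH} proved that the Airy$_2$ process is locally absolutely continuous with respect to Brownian motion. Sarkar and Vir\'ag \cite{SV} extended this to the KPZ fixed point with arbitrary initial condition. Tassopoulos and Sarkar \cite{TS} showed that the absolute continuity is mutual. These results concern the limiting process only.

\subsection{Organization of the paper}
Section \ref{s:prelim} fixes the notation and collects known facts. Section \ref{s:geo} studies geodesics on the circle. Section \ref{s:gibbs} proves a Gibbs property for arbitrary initial conditions. Theorem \ref{t:strong} is proved in Section \ref{s:strong} and Theorem \ref{t:profile} in Section \ref{s:profile}. The proof of Proposition \ref{p:fluct} is deferred to Section \ref{s:last}.

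\subsection{A few words about the proofs}
We prove a discrete analogue of the absolute continuity theorem of Sarkar and Vir\'ag \cite{SV}, and the two proofs have some ingredients in common. They use the ordering of geodesics to confine the influence of an arbitrary initial condition to some boundary data. They condition on these data, resample the rest by a Gibbs property, and are left with a question about Pitman transforms of independent Brownian motions.

Their Gibbs property is that of the Airy line ensemble, and we use a different one. We show that TASEP from any initial condition is a mixture of uniform lattice paths, pinned on a random set and conditioned to stay above a random floor. Geodesic ordering and the Pitman transform then show that the pins stay away from the starting points of future geodesics. As a result, we can shuffle the configuration in small blocks at an intermediate time and hardly change the final law. After the shuffle, the density with respect to $\pi_N$ is close to a Lipschitz function of the shape. The dynamics preserves this property.

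Several other tools are borrowed. Comparison with stationary processes through exit points follows Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}, Cator and Pimentel \cite{CP}, and Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. Our valley paths are the competition interfaces of Ferrari and Pimentel \cite{FP}. Their duality with geodesics of the reversed process goes back to \cite{BCS,Pi}.

\section{Preliminaries}\label{s:prelim}

By particle--hole symmetry we assume that $k\le N/2$, so $k/2\le\sigma^2\le k$. Limits are taken along a sequence with $k\to\infty$. A \textbf{height function} is a map $h:\Z\to\Z$ whose increments $\eta(x)=h(x)-h(x-1)$ lie in $\{0,1\}$. It is \textbf{periodic} if $\eta$ is $N$-periodic and nonconstant. We write $\eta(x,x']=h(x')-h(x)$. A point $x$ is a \textbf{peak} if $(\eta(x),\eta(x+1))=(1,0)$, and a \textbf{valley} if this pair is $(0,1)$.

\subsection{The variational formula}
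Give each residue $i$ modulo $N$ a Poisson clock of rate $\tau$. When it rings, replace $h(x)$ by $\max\{h(x-1),h(x+1)-1\}$ for all $x\equiv i$. This lowers a peak by one, turning it into a valley, and does nothing otherwise. On periodic height functions this is TASEP. We run all height functions, periodic or not, with the same clocks.

The update preserves the orders $h\le h'$ and $\eta\le\eta'$. It commutes with maxima and with adding integer constants. In particular, for two $k$-particle configurations,
\begin{equation}\label{e:contract}
\|X(\eta_t)-X(\eta'_t)\|\le\|X(\eta_0)-X(\eta'_0)\|\,.
\end{equation}
Let $S(x,\cdot)$ be the height function at time $t$ started from $\min(\cdot-x,0)$. We call $S$ the \textbf{kernel} of the interval $[0,t]$. Since $h_0(y)=\max_x(h_0(x)+\min(y-x,0))$,
\begin{equation}\label{e:var}
h_t(y)=\max_{x\in\Z}\big(h_0(x)+S(x,y)\big)\,.
\end{equation}
A point $x$ is a \textbf{$\delta$-maximizer} for $h_0$ at $y$ if it attains this maximum up to $\delta\sigma$. For $\delta=0$ we call it a \textbf{maximizer}. Preservation of the order $\eta\le\eta'$ and \eqref{e:var} give the following.

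\begin{property}[Ordering]\label{p:order}
The increment $\nabla S(x,y)=S(x,y)-S(x,y-1)$ is nondecreasing in $x$. If $x$ and $x'$ are maximizers for $h_0$ at $y-1$ and $y$ respectively, then $\nabla S(x,y)\le\eta_t(y)\le\nabla S(x',y)$.
\end{property}

\begin{property}[Symmetry]\label{p:sym}
The array $S(-y,-x)$ is the kernel for the clocks reversed in time and reflected in space.
\end{property}

Indeed, $S$ is the max-plus product of the kernels $\min(y-x,0)-\mathbf 1\{x=y\equiv i\}$ of the successive rings. This expression is invariant under $(x,y,i)\mapsto(-y,-x,-i)$.

\subsection{Stationary pairs and the Pitman transform}
A periodic configuration has \textbf{tilt} $a$ if it has $n=k+\lfloor a\sigma\rfloor$ particles per period. We set
\[\osc(h)=\sigma^{-1}\Big(\max_x(h(x)-nx/N)-\min_x(h(x)-nx/N)\Big)\,.\]
For a uniform configuration of fixed tilt $a$, the function $x/N\mapsto(h(x)-h(0)-\rho x)/\sigma$ converges in law to a periodically extended Brownian bridge plus the drift $a$. This is the invariance principle for sampling without replacement \cite[Theorem 24.1]{Bi}.

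A \textbf{stationary pair} of tilt $K>0$ is a pair $\eta^-\le\eta^+$ of tilts $-K$ and $K$ whose joint law is invariant under the common clocks. Both marginals are uniform. A \textbf{discrepancy} is a site where $\eta^-$ and $\eta^+$ differ.

The law of the pair is given by a discrete Pitman transform \cite{An,FM}. We use \cite[Theorem 1.1]{Ma} with $q=0$, reflected in space. Take independent uniform configurations $\alpha$ and $\eta^+$ of tilts $-K$ and $K$. Match the particles of $\alpha$ one by one, each to the first unmatched particle of $\eta^+$ at its own site or cyclically to its left. The matched particles of $\eta^+$ form $\eta^-$. No search passes a particle that remains unmatched, so we have the following.

\begin{property}\label{p:pitman}
If $x$ is a discrepancy, then $\alpha(x,x+r]\le\eta^-(x,x+r]$ for $0\le r<N$.
\end{property}

The next bound is proved in Section \ref{s:last}. Let $J_n=\tau n(N-n)/(N(N-1))$ be the stationary current across a bond.

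\begin{proposition}\label{p:fluct}
Start from a uniform configuration of $n$ particles, with $h_0(0)=0$. There is an absolute constant $C$ such that
\[\E\max_y|h_t(y)-ny/N+J_nt|^2\le C\big(n+tn^{3/2}/\sigma\big)\,.\]
\end{proposition}

\subsection{Time reversal}
In the \textbf{reversed dynamics} each valley is raised by one at rate $\tau$. A periodic height function has equally many peaks and valleys per period, so its total jump rate is the same in both dynamics. This gives the following.

\begin{property}[Reversal]\label{p:rev}
The density of a trajectory on $[0,t]$ under TASEP equals the density of its time reversal under the reversed dynamics. In particular, the two dynamics are adjoint with respect to the uniform measure. If $\eta$ is stationary, then $\check\eta_u(x)=\eta_{t-u}(1-x)$ is a stationary TASEP.
\end{property}

By reflection, the reversed dynamics also satisfies \eqref{e:contract}.

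\section{Geodesics on the circle}\label{s:geo}

Let $v=\tau(N-2k)/(N-1)$. For the kernel of a time interval of length $t$, put
\[\omega=\omega(x,y)=\frac{x-y+vt}{N},\qquad \hat S(x,y)=\frac{S(x,y)+\rho(x-y)+J_kt}{\sigma}\,.\]
Thus $\omega$ counts windings around the circle relative to the characteristic. In this section and the next two, probability bounds are asserted for all large $N$.

\begin{lemma}\label{l:exit}
Fix $\e,T>0$ and let $M$ be large enough in terms of $\e,T$. Fix $a\in\R$ and $\lambda>0$, and let $t=t_N\le T$. With probability at least $1-\e$, for every $h_0$ of tilt $a$ with $\osc(h_0)\le M$, every maximizer $x$ at every $y$ satisfies
\[|\omega(x,y)-2at|\le\lambda t+4M/\lambda\,.\]
\end{lemma}

\begin{proof}
Let $a_N=\lfloor a\sigma\rfloor/\sigma$ and $n=k+a_N\sigma$. Then $J_n=J_k+a_N\sigma v/N-a_N^2\sigma N/(N-1)$. Hence
\[h_0(x)+S(x,y)-\frac{ny}N+J_nt=\Big(h_0(x)-\frac{nx}N\Big)+\sigma\Big(\hat S+a_N\omega-\frac{a_N^2tN}{N-1}\Big)\,.\]
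Apply this to a stationary process, and use \eqref{e:var} and Proposition \ref{p:fluct} at times $0$ and $t$. We get
\begin{equation}\label{e:Ea}
\limsup_N\E E_a^2\le C(1+T),\qquad\text{where } E_a=\max_y\big|\max_x(\hat S+a_N\omega)-a^2t\big|\,.
\end{equation}
The constant does not depend on $a$. So $E_a,E_{a-\lambda},E_{a+\lambda}\le M$ with probability at least $1-\e$. On this event a maximizer as in the statement satisfies
\[\hat S+a_N\omega\ge a^2t-2M,\qquad \hat S+(a\pm\lambda)_N\,\omega\le(a\pm\lambda)^2t+M\,.\]
Subtracting gives the claim.
\end{proof}

\begin{lemma}\label{l:incr}
Fix $t,D,\e>0$ and let $K$ be large enough. Each of the following holds with probability at least $1-\e$, simultaneously for all $x,y$ with $|\omega(x,y)|\le D$.
\begin{enumerate}
\item[(i)] $\eta_t^-(y)\le\nabla S(x,y)\le\eta^+_t(y)$, where $\eta^\pm$ is a stationary pair of tilt $K$ run with the clocks of $S$.
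\item[(ii)] $\theta^-(x)\le S(x-1,y)-S(x,y)\le\theta^+(x)$. Here $\theta^\pm(1-\cdot)$ has the law of a stationary pair of tilt $K$, and is a function of the clocks of $S$ and of independent randomness.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{l:exit} with $\lambda=1$ and $a=\pm K$. The level $M$ can be chosen independently of $K$. So for large $K$, all maximizers for $\eta^+$ have $\omega>D+1$ and all maximizers for $\eta^-$ have $\omega<-D-1$. Property \ref{p:order} gives (i). Part (ii) is part (i) for the kernel in Property \ref{p:sym}, with $D+1$ in place of $D$.
\end{proof}

The next lemma handles all initial conditions at once.

\begin{lemma}\label{l:sandwich}
Fix $t,\e>0$. There are $D$ and $K$ such that the following holds with probability at least $1-\e$. For every $k$-particle initial condition $\eta_0$, all $1$-maximizers satisfy $|\omega|\le D$, and
\[\eta^-_u\le\eta_u\le\eta_u^+\qquad\text{for all }u\ge t,\]
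where $\eta^\pm$ is a stationary pair of tilt $K$. Consequently $X(\eta_{t_N})$ is tight whenever $t_N\ge t$.
\end{lemma}

\begin{proof}
We discard finitely many events of small probability. By \eqref{e:Ea} with $a=\pm1$, there is a constant $M$ such that $\hat S\le M-|\omega|/2$ everywhere. By \eqref{e:Ea} with $a=0$, we may also assume that for each $y$ some $x$ has $\hat S(x,y)\ge-M$. Such an $x$ has $|\omega|\le4M$. Lemma \ref{l:incr}(ii) bounds the oscillation of $\hat S(\cdot,y)$ over $|\omega|\le4M+1$, uniformly in $y$. So there is a constant $M'$ with $\hat S\ge-M'$ whenever $|\omega|\le1$.

The periodic function $h_0(x)-\rho x$ attains its maximum at a point with $|\omega|\le1$. Hence every $1$-maximizer has $\hat S\ge-M'-1$, and therefore $|\omega|\le D:=2(M+M'+1)$. Property \ref{p:order} and Lemma \ref{l:incr}(i) give the ordering at time $t$, and the dynamics preserves it. The increments of $X(\eta_{t_N})$ then lie between those of two tight sequences of continuous functions. This gives tightness.
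\end{proof}

We also need paths that are determined by a single trajectory.

\begin{definition}
A valley at $x$ disappears when a jump occurs at $x-1$ or $x+1$, and the location of that jump becomes a valley. A \textbf{valley path} follows a valley forwards in time, moving to the location of each such jump. Likewise, a peak at $x$ is created by a jump at $x-1$ or $x+1$. A \textbf{peak path} follows a peak backwards in time, moving to the location of each such jump.
\end{definition}

Distinct peaks are at distance at least two. So peak paths of one process keep their order, and merge if they meet. A valley path cannot cross a peak path of the same process. Indeed, they never occupy the same point, and to exchange places at a jump at $x$ they would need the occupation of $x-1$ or $x+2$ to change. The map $\eta\mapsto\check\eta$ of Property \ref{p:rev} turns valley paths into reflected peak paths.

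Peak paths are geodesics in the following sense.

\begin{lemma}\label{l:geo}
Let $p$ be a peak path of $h$ on $[0,t]$, and let $g$ be any height function run with the same clocks. Then $u\mapsto(g_u-h_u)(p(u))$ is nondecreasing. In particular, $p(0)$ is a maximizer for $h_0$ at $p(t)$.
\end{lemma}

\begin{proof}
While $p$ rests at a peak, the clock there does not ring, so both heights are constant. When it rings, $p$ moves forwards in time to a neighbour, whose heights are not updated. A step to the right changes $h$ by $0$ and $g$ by at least $0$. A step to the left changes $h$ by $-1$ and $g$ by at least $-1$. For the last claim take $g_0=\min(\cdot-p(0),0)$.
\end{proof}

\begin{lemma}\label{l:corridor}
Let $\eta^-\le\eta\le\eta^+$ on a time interval $[s_0,s]$. At time $s$, suppose that $y_1<y_2<y_3<y_4$ are peaks and that there is no discrepancy in $[y_1,y_4+1]$. Let $p_1,p_2$ be the peak paths of $\eta^+$ from $y_1,y_2$. Let $p_3,p_4$ be the peak paths of $\eta^-$ from $y_3,y_4$. Assume that $p_1(s_0)\ne p_2(s_0)$ and $p_3(s_0)\ne p_4(s_0)$.

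Then every valley path of $\eta$ on $[s_0,s]$ that ends in $(y_2,y_3)$ is a valley path of $\eta^+$.
\end{lemma}

\begin{proof}
By assumption $p_1+2\le p_2$ and $p_3+2\le p_4$ throughout. The function $\ell_u=h_u^+-h_u^-$ is nondecreasing in space. By Lemma \ref{l:geo},
\[\ell_u(p_1(u))\ge\ell_s(y_1)=\ell_s(y_4)\ge\ell_u(p_4(u))\,.\]
So whenever $p_1(u)\le p_4(u)$, there is no discrepancy in $(p_1(u),p_4(u)]$.

We show by backward induction over the rings that $p_2\le p_3$, and that both are peak paths of all three processes. Suppose that this holds on $[u,s]$, where $u$ is a ring time. Then $p_1(u-)<p_2(u)\le p_3(u)<p_4(u-)$. For $x\in\{p_2(u),p_3(u)\}$, the three configurations therefore agree at $x$ and $x+1$, both at time $u$ and at time $u-$. So their peak paths through $x$ either all stay, or all move to the neighbour whose clock rang. Peak paths of $\eta$ keep their order, which closes the induction.

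A valley path of $\eta$ that ends in $(y_2,y_3)$ stays strictly between $p_2$ and $p_3$. There $\eta=\eta^+$.
\end{proof}

\section{A Gibbs property for arbitrary initial conditions}\label{s:gibbs}

Fix $s>0$ and a periodic initial height function $g$ with $k$ particles. Start a valley path from every valley of $g$. The positions of these paths at time $s$ are the \textbf{pins}. They form a nonempty periodic set $\cP\subset\Z$.

\begin{theorem}\label{t:gibbs}
On an extension of the probability space there is a random function $b:\Z\to\Z\cup\{-\infty\}$, with $b(x+N)=b(x)+k$, that has the following property. Given $\cP$, $b$ and $h_s|_{\cP}$, the function $h_s$ is uniform among the periodic $k$-particle height functions that take the given values on $\cP$ and satisfy $h\ge b$.
\end{theorem}

\begin{proof}
Identify a height function $h$ with the set of cells $\{(x,j)\in\Z^2:j\le h(x)\}$. The reversed dynamics can add the cell $(x,j)$ once its predecessors $(x-1,j-1)$ and $(x+1,j)$ are present. We use the usual last passage construction of this growth process; see \cite[Section 2.1]{SS}.

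Give the cells exponential weights $w$ of rate $\tau$, invariant under translation by $(N,k)$ and otherwise independent. Let $G(c,c')$ be the largest weight of a chain of cells from $c$ to $c'$ with steps $(1,1)$ and $(-1,0)$, both ends included. Put $G(c,c')=-\infty$ if there is no chain. Almost surely, distinct chains with the same last cell have distinct weights. Indeed, $Nj-kx$ increases strictly along a chain and is invariant under the translation, so a chain is determined by its last cell and the set of translation classes that it visits.

Started from $h$, the reversed dynamics adds a cell $c'\notin h$ at time
\[T^h(c')=\max_{c\notin h}G(c,c')\,.\]
For $c'\in h$ this formula gives $-\infty$. Call $e$ a \emph{valley cell} if it is absent from $g$ but both its predecessors are in $g$. The state at time $s$ equals $g$ exactly when
\begin{equation}\label{e:hit}
T^h(c')\le s\ \text{ for all }c'\in g,\qquad T^h(e)>s\ \text{ for all valley cells }e\,.
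\end{equation}
Take the product of counting measure on $h$ and the law of $w$, and restrict it to \eqref{e:hit}. By Property \ref{p:rev} this is a probability measure. Under it, the trajectory read backwards is TASEP started from $g$, with $h_s=h$. Given $w$, the function $h$ is uniform among the solutions of \eqref{e:hit}.

For a valley cell $e$, let $c(e)\notin h$ be the cell that attains $T^h(e)$. It is found by starting at $e$ and repeatedly stepping to the predecessor that was added last, until both predecessors are in $h$. The predecessor added last by the reversed dynamics is the one removed first by TASEP. So this procedure traces the valley path from $e$, and the columns of the cells $c(e)$ are exactly the pins.

Now condition on $w$ and on all the cells $c(e)$. The height functions that satisfy \eqref{e:hit} and produce these cells are those that contain no $c(e)$ and contain the set
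\[\{c:G(c,c')>s\text{ for some }c'\in g\}\cup\{c:G(c,e)>G(c(e),e)\text{ for some valley cell }e\}\,.\]
Let $b(x)$ be the supremum of the $j$ for which $(x,j)$ is in this set. The second condition says that $h\ge b$. The first involves only $h|_\cP$. Conditioning further on $h|_\cP$ proves the theorem.
\end{proof}

Away from the pins, the height function stays macroscopically above the floor $b$.

\begin{lemma}\label{l:gap}
For all $\delta,\e>0$ there is $\delta'>0$ such that, with probability at least $1-\e$, we have $h_s(x)-b(x)>\delta'\sigma$ at every $x$ at distance at least $\delta N$ from $\cP$.
\end{lemma}

\begin{proof}
We may take $\delta<1$. By Lemma \ref{l:sandwich} we can work on the event $\osc(h_s)\le M$. Cut the circle into a bounded number of intervals of length about $\delta N/10$. It suffices to treat one interval $I$, on the event that $I$ and its left and right neighbours $I_1,I_2$ contain no pin.

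Condition on $\cP$, on $b$, on $h_s$ outside the interior of $I_1\cup I\cup I_2$, and on the configuration in $I$. The total number $m$ of particles in $I_1\cup I_2$ is now known. By Theorem \ref{t:gibbs}, the number in $I_1$ equals $j$ with probability proportional to
\[\binom{|I_1|}{j}\binom{|I_2|}{m-j}p(j)\,.\]
Here $p(j)$ is the probability that uniform arrangements in $I_1$ and $I_2$ give $h\ge b$. Moving a particle from $I_2$ to $I_1$ raises $h$, so $p$ is nondecreasing. Unless $b=-\infty$ on $I$, we have $\min_I(h_s-b)=j-j_0$ for a known integer $j_0$.

Call $j$ typical if $j$ and $m-j$ are within $M\sigma$ of $\rho|I_1|$ and $\rho|I_2|$ respectively. This holds on our event. Within distance $2\sigma$ of a typical value, consecutive products of binomial coefficients have ratio $1+O(1/\sigma)$, with constants depending on $M$ and $\delta$. Let $\delta'\le1$. Each integer in $[j_0+\delta'\sigma,j_0+(1+\delta')\sigma]$ is then at least $c(M,\delta)$ times as likely as any typical $j\in[j_0,j_0+\delta'\sigma]$. So these typical values have total probability at most $C(M,\delta)(\delta'+1/\sigma)$.
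\end{proof}

\section{Proof of Theorem \ref{t:strong}}\label{s:strong}

We first show that the future does not see the pins. This reduces to the absence of certain cone points of Brownian motion. Write $B(z,z']=B(z')-B(z)$.

\begin{lemma}\label{l:cone}
Let $B_1,\dots,B_4$ be independent periodically extended standard Brownian bridges, each with a constant drift added. Almost surely there are no $z\in\R$ and $r_0>0$ for which either of the following holds.
\begin{enumerate}
\item[(a)] $B_1(z,z+r]\le B_2(z,z+r]\le B_3(z,z+r]$ for all $r\in[0,r_0]$.
\item[(b)] For some $i\ne j$ and all $r\in[0,r_0]$,
\[B_1(z,z+r]\le\min\{B_2(z,z+r],B_3(z,z+r]\}\quad\text{and}\quad B_i(z-r,z]\le B_j(z-r,z]\,.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The claim is local. By absolute continuity we may replace the bridges by Brownian motions, fix $r_0$, and restrict $z$ to a bounded interval. Cover this interval by intervals of length $\gamma$, and put $\kappa=\gamma^{0.45}$. Almost surely, for small $\gamma$ every $B_i$ oscillates by at most $\kappa$ on each of them. If one of them contains a point $z$ as above, then the inequalities hold up to an error $2\kappa$, for time $r_0/2$, for the increments taken outwards from its endpoints.

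A planar Brownian motion started at the apex of a wedge of angle $\beta$ stays within distance $O(\kappa)$ of the wedge for a fixed time with probability $O(\kappa^{\pi/\beta})$; see \cite{Sp}. Project $(B_1,B_2,B_3)$ on the plane orthogonal to $(1,1,1)$. The wedge in (a) has angle $\pi/3$, which gives $O(\kappa^3)$. The first condition in (b) is a wedge of angle $2\pi/3$, which gives $O(\kappa^{3/2})$. The second condition in (b) involves independent increments and gives a further factor $O(\kappa)$. Since $\gamma^{-1}\kappa^{5/2}\to0$, a union bound finishes the proof.
\end{proof}

\begin{proposition}\label{p:sep}
Fix $s,\e>0$ and any sequence of initial conditions. Let $\cP$ be the set of pins at time $s$, and let $S$ be the kernel of $[s,2s]$. There is $\delta>0$ such that, with probability at least $1-\e$, no $\delta$-maximizer for $h_s$ lies within distance $\delta N$ of $\cP$.
\end{proposition}

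\begin{proof}
As before, we discard finitely many events of small probability. Configurations without a time index are taken at time $s$.

By Lemma \ref{l:sandwich} we have $\eta^-_u\le\eta_u\le\eta^+_u$ for $u\in[s/2,s]$, where $\eta^\pm$ is a stationary pair of some tilt $K$. Apply Lemmas \ref{l:sandwich} and \ref{l:incr}(ii) to $S$. We get a reflected stationary pair $\theta^\pm$, independent of the evolution up to time $s$, such that every $\delta$-maximizer $x$ with $\delta\le1$ satisfies
\begin{equation}\label{e:max}
\eta(x,x+r]\le\theta^+(x,x+r]+\delta\sigma,\qquad \theta^-(x-r,x]\le\eta(x-r,x]+\delta\sigma
\end{equation}
for $0\le r\le N$.

\medskip\noindent\textbf{Step 1.} There is $\delta_1>0$ such that, outside an event of small probability, no $\delta_1$-maximizer is within $\delta_1N$ of a discrepancy of $\eta^\pm$.

Let $\alpha$ be the configuration attached to $\eta^\pm$ in Property \ref{p:pitman}. Let $\beta$ be the corresponding reflected configuration for $\theta^\pm$. Then $\alpha,\eta^+,\theta^+,\beta$ are independent and uniform.

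Suppose that the claim fails. Then, along a subsequence and for some $\delta_N\to0$, the following has probability bounded below: some $x_N\in[0,N)$ satisfies \eqref{e:max} with $\delta=\delta_N$ and is within $\delta_NN$ of a discrepancy. By Skorokhod representation, we may assume that the rescaled height functions of $\alpha,\eta^+,\theta^+,\beta$ converge almost surely to $B_1,\dots,B_4$, and that the shape of $\eta$ converges as well. With positive probability such points $x_N$ exist for infinitely many $N$. Pass to a further subsequence with $x_N/N\to z$.

Property \ref{p:pitman}, the ordering $\eta^-\le\eta\le\eta^+$ and the first inequality in \eqref{e:max} give
\[B_1(z,z+r]\le\min\{B_2(z,z+r],B_3(z,z+r]\}\qquad\text{for }0\le r<1\,.\]
If $z$ is a limit point of rescaled discrepancies of $\theta^\pm$, then the reflected Property \ref{p:pitman} gives $B_4(z-r,z]\le B_3(z-r,z]$ for $0\le r<1$. Otherwise $\theta^-=\theta^+$ in a macroscopic neighbourhood of $x_N$. In that case the second inequality in \eqref{e:max} gives $B_3(z-r,z]\le B_2(z-r,z]$ for small $r$. Both cases contradict Lemma \ref{l:cone}(b).

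\medskip\noindent\textbf{Step 2.} There is $s_0\in(s/2,s)$ such that, outside an event of small probability, every pin within $\delta_1N/4$ of a $\delta_1$-maximizer is the endpoint of a valley path of $\eta^+$ on $[s_0,s]$.

In Lemma \ref{l:exit}, with $a=\pm K$, choose first $\lambda$ large and then $s-s_0$ small. We can thus assume that all maximizers for $\eta^\pm_{s_0}$ over $[s_0,s]$ have $|\omega|\le\delta_1/10$. We can also assume that every interval of length $\delta_1N/10$ contains a peak of $\eta^+$. Otherwise $\eta^+$ is constant on half of such an interval, which contradicts the tightness of $\osc(h^+_s)$.

Given a $\delta_1$-maximizer $x$, choose peaks $y_1,\dots,y_4$ of $\eta^+$ with $(y_i-x)/(\delta_1N)$ in
\[[-0.9,-0.8],\quad[-0.5,-0.4],\quad[0.4,0.5],\quad[0.8,0.9]\]
respectively. By Step 1 there is no discrepancy in $[y_1,y_4+1]$. By Lemma \ref{l:geo}, the positions $p_i(s_0)$ of the paths in Lemma \ref{l:corridor} are maximizers. The bound on $\omega$ shows that they are distinct. Lemma \ref{l:corridor} now gives the claim.

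\medskip\noindent\textbf{Step 3.} By Property \ref{p:rev}, $\check\eta_u(x)=\eta^+_{s-u}(1-x)$ for $u\in[0,s-s_0]$ is a stationary TASEP. On an extension of the probability space, it is driven by clocks that are independent of $\eta^+_s$ and of $\theta^\pm$.

If $y$ is the endpoint of a valley path of $\eta^+$ on $[s_0,s]$, then $-y$ is the position at time $0$ of a peak path of $\check\eta$. By Lemma \ref{l:geo}, $-y$ is a maximizer for $\check\eta_0$. Apply Lemmas \ref{l:exit} and \ref{l:incr}(ii) to $\check\eta$. They give the second inequality of \eqref{e:max} for $\check\eta_0$ at $-y$, with $\delta=0$. After reflection it reads
\begin{equation}\label{e:old}
\theta^*(y,y+r]\le\eta^+(y,y+r]\qquad\text{for }0\le r\le N\,.
\end{equation}
Here $\theta^*$ is a uniform configuration of fixed tilt, and $\theta^*,\eta^+,\theta^+$ are independent. Outside an event of small probability, \eqref{e:old} holds for all such $y$.

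Now suppose that, for some $\delta_N\to0$ and with probability bounded below, none of the discarded events occurs and a pin lies within $\delta_NN$ of a $\delta_N$-maximizer $x_N$. By Step 2 that pin satisfies \eqref{e:old}. By Step 1, $\eta=\eta^+$ within distance $\delta_1N$ of $x_N$. Pass to the limit as in Step 1, with $B_1,B_2,B_3$ now the limits of $\theta^*,\eta^+,\theta^+$. Then \eqref{e:old} and the first inequality in \eqref{e:max} contradict Lemma \ref{l:cone}(a).
\end{proof}

Next we define the shuffle. For an integer $m\ge2$ let $x_i=\lfloor iN/(2m)\rfloor$. In the first stage, permute the sites of each block $(x_{2i},x_{2i+2}]$ uniformly at random, independently for the $m$ blocks of the circle. In the second stage, do the same with the blocks $(x_{2i-1},x_{2i+1}]$. Each stage keeps the heights at the ends of its blocks. Let $R_m$ be the resulting Markov kernel, and let $P_t$ be the semigroup of TASEP.

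\begin{proposition}\label{p:shuffle}
Fix $s>0$, and let $\mu_N^s$ be the law of $\eta_s$ for any sequence of initial conditions. Then
\[\lim_{m\to\infty}\limsup_{N\to\infty}\|\mu^s_NP_s-\mu^s_NR_mP_s\|_\TV=0\,.\]
\end{proposition}

\begin{proof}
Let $h=h_s$, and let $h'$ be the result of the shuffle. Construct $h''$ from $h$ with the same permutations, but reject the permutation of a block if the block contains a pin or if the result would violate the constraint of staying at or above $b$. The proposals are symmetric. By Theorem \ref{t:gibbs}, each stage of this constrained shuffle preserves the conditional law of $h$. So $h''$ has the law of $h$.

Fix $\e>0$ and take $\delta$ from Proposition \ref{p:sep}. Take $\delta'\le\delta/2$ from Lemma \ref{l:gap}, applied with $\delta/2$. We claim that, for large $m$ and then large $N$, with probability at least $1-\e$ both shuffles stay within $\delta'\sigma$ of $h$ after each stage.

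For the constrained shuffle, the functions before and after a stage both have the law of $h$, and they agree at the ends of the blocks. So the claim follows from tightness. For the free shuffle, the rescaled deviations from the linear interpolation in the blocks converge to $m$ independent Brownian bridges of length $1/m$. Their supremum tends to zero in probability as $m\to\infty$. The linear interpolation is close to $h$ by tightness. This proves the claim.

Suppose that the events of the claim, of Proposition \ref{p:sep} and of Lemma \ref{l:gap} all occur, and that $3/m<\delta/2$. Let $x$ be at distance at least $\delta N$ from $\cP$. Consider the second-stage block containing $x$ and the first-stage blocks that meet it. They contain no pin, and $h-b>\delta'\sigma$ on them. So none of their permutations is rejected, and $h'(x)=h''(x)$.

Run $h'$ and $h''$ with the clocks of $[s,2s]$, which are independent of both. Every maximizer for $h'$ or $h''$ is a $\delta$-maximizer for $h$. It is therefore at distance at least $\delta N$ from $\cP$, and $h'=h''$ there. By \eqref{e:var}, the two height functions coincide at time $2s$. This coupling fails with probability at most $3\e$.
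\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strong}]
Tightness is part of Lemma \ref{l:sandwich}. Let $\mu_N$ be the law of $\eta_{t_N}$. Put $s=t/3$ and fix $\e>0$. We may pass to subsequences freely, and so assume that $X(\eta_s)$ converges in law. Write $\|\cdot\|_1$ for the total mass of the absolute value of a signed measure. By Proposition \ref{p:shuffle}, we can fix $m$ such that
\begin{equation}\label{e:one}
\limsup_N\|\mu_N-\mu_N^sR_mP_{t_N-s}\|_1\le\e\,.
\end{equation}

We first approximate the density of $\mu^s_NR_m$. Let $c$ be the vector of particle counts in the first-stage blocks before the shuffle. Let $c'$ be the vector of counts in the second-stage blocks after it. Centre both by their means under $\pi_N$ and divide by $\sigma$, so that they lie in a hyperplane of dimension $m-1$. Given $c'$, the configuration is uniform, both under $\mu^s_NR_m$ and under $\pi_N$. So we only need to compare the two laws of $c'$.

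Given $c$, the numbers of particles in the left halves of the first-stage blocks are independent hypergeometric variables with variances asymptotic to $\sigma^2/(4m)$. The vector $c'$ is determined by $c$ and by the consecutive differences of these variables. By the local central limit theorem, its conditional law is within $o(1)$ in $\ell^1$ of $\sigma^{1-m}g(c,c')$, uniformly for $c$ in compact sets. Here $g(c,\cdot)$ is a nondegenerate Gaussian density with fixed covariance and with mean linear in $c$.

Since $c$ converges in law, the law of $c'$ is within $o(1)$ of $\sigma^{1-m}\bar g(c')$ for a continuous probability density $\bar g$. Under $\pi_N$ the same holds with a positive Gaussian density $g_0$. Approximate $\bar g/g_0$ in $L^1(g_0)$ by a bounded Lipschitz function. This gives a bounded Lipschitz $F:\C\to\R$ with
\begin{equation}\label{e:two}
\limsup_N\|\mu^s_NR_m-F(X)\pi_N\|_1\le\e\,.
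\end{equation}

By Property \ref{p:rev}, $(F(X)\pi_N)P_{t_N-s}=F_N(X)\pi_N$, where $F_N(X(\eta))$ is the expectation of $F(X)$ after running the reversed dynamics from $\eta$ for time $t_N-s$. By \eqref{e:contract}, the bound and the Lipschitz constant of $F$ are valid for $F_N$ too. Extend $F_N$ to $\C$ with the same constants. Along a subsequence, $F_N$ converges uniformly on compact sets to a bounded Lipschitz function $F_\infty$. The shape is tight under $\pi_N$, so \eqref{e:one} and \eqref{e:two} give
\[\limsup_N\|\mu_N-F_\infty(X)\pi_N\|_1\le2\e\,.\]

By lower semicontinuity under weak convergence, $\|\mu-F_\infty\nu\|_1\le2\e$. So the singular part of $\mu$ has mass at most $2\e$. As $\e$ is arbitrary, $\mu\ll\nu$. For b/ounded continuous $\varphi$ we have
\[\sum_\eta|F_\infty-\varphi|(X(\eta))\,\pi_N(\eta)\to\int|F_\infty-\varphi|\,d\nu\,.\]
Hence, along our subsequence, the two sides in Definition \ref{d:tv} differ by at most $4\e+o(1)$. Every subsequence has such a further subsequence for every $\e$, which proves the theorem.
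\end{proof}

\section{Proof of Theorem \ref{t:profile}}\label{s:profile}

Let $X_t=X(\eta_t(\cdot+\lfloor vt\rfloor))$ be the shape in the moving frame. Rotations preserve $\pi_N$ and commute with the dynamics, so Theorem \ref{t:strong} applies to $X_t$. From now on $k/N$ stays in a compact subset of $(0,1)$. We use two known results.

\begin{theorem}\label{t:known}
\begin{enumerate}
\item[(i)] \emph{(Schmid and Sly \cite[Theorem 1.1]{SS}.)} For each $\e\in(0,1)$, the quantity $\inf\{t:d_N(t)<\e\}$ is bounded away from $0$ and $\infty$ as $N\to\infty$.
\item[(ii)] \emph{(Baik and Liu \cite[Theorem 2.1]{BL}.)} Start with particles at $-k+1,\dots,0$ modulo $N$ and with $h_0(0)=0$. Take finitely many pairs $(z_i,t_i)\in[0,1]\times(0,\infty)$, and let $y_i=\lfloor z_iN+(1-2\rho)t_i\tau\rfloor$. Then the variables
\[\sigma^{-1}\big(h_{t_i}(y_i)-\rho y_i+\rho(1-\rho)t_i\tau\big)\]
converge jointly in law, and the limit does not depend on the density.
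\end{enumerate}
\end{theorem}

For equal times, \cite{BL} gives the limit of the joint distribution function at distinct thresholds. These form a dense set, which suffices for (ii). Note that $v-(1-2\rho)\tau=o(N)$. So by tightness, for the step initial condition $(X_s,X_{s+t})$ converges in law in $\C^2$ for all $s,t>0$.

Weak convergence for general initial conditions is the subject of \cite{BLL,ACS}. We include a short derivation of the case that we need.

\begin{proposition}\label{p:Q}
For $t>0$ and $f\in\C$ there is a law $Q_t(f,\cdot)$, independent of the density, such that $X_t$ converges in law to $Q_t(f,\cdot)$ whenever $X_0\to f$.
\end{proposition}

\begin{proof}
Let $\varphi$ be bounded and Lipschitz. By \eqref{e:contract}, the functions $U_N(X_0)=\E[\varphi(X_t)\mid X_0]$ are uniformly bounded and uniformly Lipschitz. Extend them to $\C$, and let $U$ be a subsequential limit. For the step initial condition, let $\mu^s$ be the limit law of $X_s$. By the Markov property, for bounded continuous $\psi$,
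\[\int\psi U\,d\mu^s=\lim_N\E[\psi(X_s)\varphi(X_{s+t})]\,.\]
The right side depends on neither the subsequence nor the density. So $U$ is determined on the support of $\mu^s$.

By Theorem \ref{t:known}(i) and lower semicontinuity, $\|\mu^s-\nu\|_\TV\to0$ as $s\to\infty$. Since $\nu$ has full support, the union of the supports of the $\mu^s$ is dense. Thus $U$ is unique, and $\E\varphi(X_t)\to U(f)$ whenever $X_0\to f$. Tightness completes the proof.
\end{proof}

\begin{lemma}\label{l:time}
If $t_N\to t>0$, then $d_N(t_N)-d_N(t)\to0$.
\end{lemma}

\begin{proof}
We first show that if $u=u_N\to0$ and $X_0$ is tight and independent of the clocks, then $X_u-X_0\to0$ in probability. By Lemma \ref{l:exit} with large $\lambda$, the supremum of $|\omega|$ over all maximizers tends to zero in probability. By \eqref{e:var}, the difference of two solutions at $y$ lies between the values of their initial difference at their two maximizers. So for two tight initial shapes,
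\begin{equation}\label{e:same}
(X_u-X_0)-(X'_u-X'_0)\to0\qquad\text{in probability}.
\end{equation}
Take $X_0$ and $X_0'$ independent and stationary. Then $X'_u-X'_0$ is tight and independent of $X_0$. By \eqref{e:same}, any subsequential limit $Z$ satisfies $B+Z\overset d=B$, where $B$ is an independent Brownian bridge. Characteristic functions show that $Z=0$. Now \eqref{e:same} gives the claim for every tight $X_0$.

By the Markov property and Lemma \ref{l:sandwich}, it follows that $X_{t_N}-X_t\to0$ in probability for any sequence of initial conditions. By Theorem \ref{t:strong}, the distances to $\pi_N$ at the two times differ by $o(1)$. Apply this to the worst initial conditions for each of the two times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:profile}]
The last assertion follows from Proposition \ref{p:Q} and Theorem \ref{t:strong}. Every $f\in\C$ is a limit of shapes, so $\liminf_Nd_N(t)\ge\mathsf d(t)$.

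For the upper bound, fix $s>0$ and take initial conditions that attain $d_N(s+t)$. By tightness and Skorokhod representation, any subsequence has a further one along which $X_s$ converges almost surely to a random $f\in\C$. Given $\eta_s$, the conditional law of $\eta_{s+t}$ is then at distance $\|Q_t(f,\cdot)-\nu\|_\TV+o(1)$ from $\pi_N$. By convexity and bounded convergence,
\[\limsup_Nd_N(s+t)\le\mathsf d(t)\,.\]
Letting $s=s_N\to0$ slowly and using Lemma \ref{l:time}, we get $\limsup_Nd_N(t)\le\mathsf d(t)$. Thus $d_N(t)\to\mathsf d(t)$.

Lemma \ref{l:time} also shows that $\mathsf d$ is continuous. Its limits at $0$ and $\infty$ follow from Theorem \ref{t:known}(i). Finally, apply Theorem \ref{t:strong} to initial conditions that attain $d_N(t)$. This gives $\mathsf d(t)=\|\mu-\nu\|_\TV$ for some $\mu\ll\nu$, so $\mathsf d(t)<1$.
\end{proof}

\section{Stationary height fluctuations}\label{s:last}

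Let $Y_t$ be the total number of jumps by time $t$ in the stationary process with $n$ particles. Its diffusion constant was computed exactly by Derrida, Evans and Mukamel \cite{DEM}. In the form given by Prolhac and Mallick \cite[equation (71)]{PM},
\[\Delta:=\lim_{t\to\infty}\frac{\operatorname{Var}Y_t}{t\tau}=\frac{2N}{N-1}\sum_{r=1}^nr^2\binom N{n+r}\binom N{n-r}\binom Nn^{-2}\,.\]
The ratio of binomial coefficients is at most $\prod_{i=1}^r\frac{n-i+1}{n+i}\le e^{-r^2/(2n)}$. Hence $\Delta\le Cn^{3/2}$. We turn this into a bound at finite times.

\begin{proof}[Proof of Proposition \ref{p:fluct}]
Let $A(\eta)=\max_x|h(x)-h(0)-nx/N|$. For uniform $\eta$, the sequence $(h(x)-h(0)-nx/N)/(N-x)$ is a martingale in $x$. Doob's inequality on each half of the circle gives $\E A^2\le Cn$.

Let $\bar h=N^{-1}\sum_{x=1}^N(h(x)-nx/N)$, so that $\bar h_t-\bar h_0=-Y_t/N$. The chain is finite and irreducible. Hence the limit
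\[\chi(\eta)=\lim_{t\to\infty}\E_\eta[\bar h_t-\bar h_0+J_nt]\]
exists and has stationary mean zero. The dynamics does not increase $\max|h-h'|$, so $|\chi(\eta)-\chi(\eta')|\le2A(\eta)+2A(\eta')$. It follows that $\E\chi^2\le Cn$.

In stationarity,
\[M_t=\bar h_t-\bar h_0+J_nt+\chi(\eta_t)-\chi(\eta_0)\]
is a martingale with stationary increments. So $\E M_t^2$ is linear in $t$. Letting $t\to\infty$ identifies the slope, and gives $\E M_t^2=t\tau\Delta/N^2\le Ctn^{3/2}/\sigma$. Finally, when $h_0(0)=0$,
\[\max_y|h_t(y)-ny/N+J_nt|\le|M_t|+|\chi(\eta_t)|+|\chi(\eta_0)|+A(\eta_0)+2A(\eta_t)\,.\]
Taking second moments proves the proposition.
\end{proof}

\end{document}
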